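# Partial regularity of Skyrmions and Faddeev knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of the three-dimensional Skyrme and Faddeev energies are real analytic on an open set of full measure, and continuous outside a set of Hausdorff dimension at most one. This holds for every baryon number and Hopf charge, with no symmetry or smallness assumption. The proof replaces the missing monotonicity formula by a hybrid inequality and a blow-up argument. Its new ingredient is a comparison map that retracts the spikes of a map along a tree, where the quartic term of the energy vanishes.

## 1. Introduction

Let $(M,G)$ be a smooth Riemannian 3-manifold and $N\subset\mathbb R^L$ a smooth compact submanifold, both without boundary. For a linear map $\xi$ into $\mathbb R^L$, let $\wedge^k\xi$ be the vector of its $k\times k$ minors in orthonormal bases. Fix $\kappa\ge0$ and a smooth function $V:N\to[0,\infty)$, and set
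$$E(u;U)=\int_U \big(F(du)+V(u)\big)\,d\mathrm{vol}_G,\qquad F(\xi)=|\xi|^2+|\wedge^2\xi|^2+\kappa|\wedge^3\xi|^2 .$$
For $\kappa=0$ and $V=0$ this is the Skyrme energy if $N=S^3$ and the Faddeev energy if $N=S^2$. The optional terms are the sextic term and a potential such as the pion mass term. Other positive coupling constants are absorbed by rescaling.

A map $u\in W^{1,2}_{\rm loc}(M;N)$ is a *local minimizer* if every point has a neighbourhood $\Omega$ such that $E(u;\Omega)<\infty$ and $E(u;\Omega)\le E(v;\Omega)$ for all $v\in W^{1,2}(\Omega;N)$ that equal $u$ outside a compact subset of $\Omega$.

Finite energy alone gives no continuity. If $c$ is a nonconstant smooth periodic curve in $N$ and $\phi\in W^{1,2}$ is unbounded in every ball, then $c\circ\phi$ has locally finite energy and is discontinuous everywhere.

### Previous results

Existence of minimizers with prescribed topological charge was established by Esteban [Es], Lin and Yang [LY], and Auckly and Kapitanski [AK1]. Their regularity is posed as an open problem in [AK1, §§4–5], where smoothness is conjectured.

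To my knowledge, no partial regularity or continuity theorem was known for these minimizers. Smoothness was known when the minimizer could be identified explicitly. For example, the charge-one Faddeev minimizers on a round $S^3$ are the rotated Hopf maps if the radius is at most $1$, by Guerra, Lamy and Zemas [GLZ]. The preprint [CS, Theorem 7.2] extends this to radius $\sqrt2$.

Two general theories come close.

- **Unconstrained maps.** Following Evans [Ev], almost everywhere regularity for classes of polyconvex integrals was proved by Fusco and Hutchinson [FH], Esposito and Mingione [EMi], and Carozza and Passarelli di Napoli [CP]. Their comparison maps do not respect a manifold constraint. General polyconvex integrals can have singular minimizers, even in two dimensions [GT].
- **Constrained maps.** Luckhaus [Lu] allows any compact target, but needs an integrand bounded above and below by the same power of $|du|$. The projection method of Hardt, Kinderlehrer and Lin [HKL, HL] has been extended to quasiconvex, double phase and fractional energies [Ho, DM, Vi]. For quartic growth it needs $\pi_1(N)=\pi_2(N)=\pi_3(N)=0$. This excludes both models, whose solitons exist because $\pi_3(N)\ne0$.

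### New results

Let $\Sigma$ be the complement of the largest open set on which $u$ is smooth.

**Theorem 1.** *Let $u$ be a local minimizer of $E$, for any $M,G,N,\kappa,V$ as above.*

*(a) The closed set $\Sigma$ has measure zero. If $G$, $N$ and $V$ are real analytic, then so is $u$ on $M\setminus\Sigma$.*

*(b) The map $u$ has a representative whose points of discontinuity form a set of Hausdorff dimension at most $1$. For $0<\alpha<1$, one has $\operatorname{osc}_{B_r(x)}u=O(r^\alpha)$ as $r\to0$ for all $x$ outside a set of dimension at most $1+2\alpha$.*

**Theorem 2.** *Let $M$ be Euclidean $\mathbb R^3$, or $S^3$ with any smooth metric. Let $Q$ be the degree if $N=S^3$ and the Hopf invariant if $N=S^2$. If $u$ minimizes $E$ among finite-energy maps with a given value of $Q$, then $u$ is a local minimizer, so Theorem 1 applies. If $M=\mathbb R^3$, then $\Sigma$ is compact.*

**Corollary 3.** *Fix $n\in\mathbb Z$. The set of smooth metrics on $S^3$ for which all Faddeev minimizers of Hopf invariant $n$ are smooth everywhere is open in the $C^1$ topology.*

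For $n=1$ this gives full regularity for all metrics near the round ones mentioned above.

These results settle the partial regularity problem for both models. They do not show that $\Sigma$ is always empty; that stronger conjecture remains open.

### Method

The quadratic and quartic terms scale in opposite ways, and no useful monotonicity formula is known. We follow the strategy that Vincent [Vi], adapting [HKL], uses against the same obstacle for $W^{s,p}$-harmonic maps. One projects an unconstrained competitor to the target, deduces a hybrid (Caccioppoli-type) inequality, and combines it with a blow-up. We blow up around affine maps, as in [Ev, FH].

The difficulty is the competitor. On a typical sphere $u$ is only $W^{1,2}$, so it may have thin spikes that wander all over $N$. Linear interpolation leaves the tubular neighbourhood of $N$, and the singular retractions of [HL] do not control the quartic term. However, the quartic term forces the spikes to have small *area*. We use this to move them a short distance onto a tree, and then retract along the tree. The retraction stays near $N$ and has rank one, so it costs no quartic energy.

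## 2. Removing spikes

Let $B_s\subset\mathbb R^3$ be the ball of radius $s$ about $0$. Put $B=B_1$, and let $S=\partial B$ carry the round metric. For a map $H$ on $S\times[0,1]$ write $H_t=H(\cdot,t)$. The letter $X$ denotes a tangent vector to $S$.

The first lemma uses components of distance level sets, an idea from Gromov's width estimates for surfaces [Gr, Appendix 1].

**Lemma 4.** *Let $\gamma$ be a smooth metric on $S$, and let $g:S\to\mathbb R^L$ be $1$-Lipschitz for $\gamma$. Let $Z\subset S$ be nonempty, closed and connected, with $\operatorname{Area}_\gamma(S\setminus Z)\le b^2$ for some $b>0$. Put $\rho=\operatorname{dist}_\gamma(\cdot,Z)$. Then there is a Lipschitz map $H:S\times[0,1]\to\mathbb R^L$ with $H_0=g$ such that every $H_t$ is $C$-Lipschitz for $\gamma$,*
$$\operatorname{dist}(H,g(S))\le 7b,\qquad \operatorname{dist}(H_1,g(Z))\le 8b,$$
*and almost everywhere*
$$|\partial_tH|\le C\rho,\qquad |\partial_tH\wedge\partial_XH|\le Cb|X|_\gamma .$$
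*The constant $C$ is absolute.*

*Proof.* All distances on $S$ refer to $\gamma$.

**Step 1: short separating sets.** By the coarea formula, $\int_0^\infty\mathcal H^1(\{\rho=t\})\,dt\le b^2$. So for each $i\ge1$ there is $t_i\in((2i-1)b,2ib)$ with $\mathcal H^1(\{\rho=t_i\})\le b$. Note that $b\le t_{i+1}-t_i\le3b$.

Let $U$ be a component of $\{\rho>t_i\}$. The set $\{\rho\le t_i\}$ is connected, since shortest geodesics join its points to $Z$ within it. It meets the closure of every component of $\{\rho>t_i\}$, so $S\setminus U$ is connected.

The sphere is unicoherent: two closed connected sets that cover it have connected intersection. Hence $\partial U=\overline U\cap(S\setminus U)$ is connected, and
$$\operatorname{diam}\partial U\le\mathcal H^1(\partial U)\le b .$$

Choose $x_U\in\partial U$ and put $p_i=g(x_U)$ on $U$. This defines a locally constant map $p_i$ on $\{\rho>t_i\}$. A shortest geodesic from $x\in U$ to $Z$ meets $\partial U$ after length $\rho(x)-t_i$. Therefore
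$$|g(x)-p_i(x)|\le\rho(x)-t_i+b. \tag{1}$$
If $U'\subset U$ is a component of $\{\rho>t_{i+1}\}$, then $x_{U'}\in U$. Applying (1) at $x_{U'}$ gives $|p_{i+1}-p_i|\le4b$ on $\{\rho>t_{i+1}\}$.

**Step 2: the tree.** For $t_1<\sigma\le\rho(x)$ define $\Gamma(x,\sigma)=p_1(x)$ if $\sigma\le t_2$, and
$$\Gamma(x,\sigma)=p_i(x)+\frac{\sigma-t_{i+1}}{t_{i+2}-t_{i+1}}\big(p_{i+1}(x)-p_i(x)\big)\quad\text{if } t_{i+1}<\sigma\le t_{i+2},\ i\ge1 .$$
This map is $4$-Lipschitz in $\sigma$ and takes values within $2b$ of $g(S)$. By (1),
$$|\Gamma(x,\rho(x))-g(x)|\le7b. \tag{2}$$
Moreover, $\Gamma(x,\sigma)=\Gamma(x',\sigma)$ whenever a path in $\{\rho\ge\sigma\}$ joins $x$ to $x'$.

On $\{\rho>t_1\}\times[0,1]$ put
$$\sigma(x,t)=\rho(x)-t(\rho(x)-t_2)_+,\qquad R(x,t)=\Gamma(x,\sigma(x,t)).$$
Take nearby points $(x,t)$ and $(x',t')$, with values $\sigma$ and $\sigma'$. Let $\sigma_*=\min(\sigma,\sigma')-\operatorname{dist}(x,x')$, which exceeds $t_1$. A shortest geodesic from $x$ to $x'$ lies in $\{\rho\ge\sigma_*\}$, so $\Gamma(x,\sigma_*)=\Gamma(x',\sigma_*)$. Hence
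$$|R(x,t)-R(x',t')|\le4|\sigma-\sigma'|+8\operatorname{dist}(x,x').$$
Thus $R$ is locally Lipschitz, with $|\partial_XR|\le12|X|_\gamma$ and $|\partial_tR|\le4\rho$.

Off the null set $\bigcup_i\{\rho=t_i\}$, the map $R$ is locally a fixed polygonal curve composed with the scalar function $\sigma$. So $dR$ has rank at most one almost everywhere.

**Step 3: the homotopy.** Let $\chi$ be $0$ on $[0,t_1]$, $1$ on $[t_2,\infty)$, and affine in between. Then $|\chi'|\le1/b$. Let $H$ be the concatenation of
$$H'(x,t)=g+t\chi(\rho)\big(R(x,0)-g\big)\quad\text{and}\quad H''(x,t)=g+\chi(\rho)\big(R(x,t)-g\big),$$
both understood to equal $g$ on $\{\rho\le t_1\}$.

By (2), $H'$ is continuous, each $H'_t$ is $C$-Lipschitz, and $|\partial_tH'|\le7b\chi(\rho)\le7\min(b,\rho)$. On $\{\rho\le t_2\}$ we have $H''_t=H'_1$ for all $t$. On $\{\rho\ge t_2\}$ we have $H''=R$. Hence $\partial_tH''\wedge\partial_XH''=0$ almost everywhere. This gives all the derivative bounds, and also $\operatorname{dist}(H,g(S))\le7b$.

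Finally, on $\{\rho\ge t_2\}$ we have $H_1=p_1$, which is within $t_1\le2b$ of $g(Z)$. On $\{\rho\le t_2\}$ we have $|H_1-g|\le4b$ by (1), and $\operatorname{dist}(g,g(Z))\le 4b$. ∎

The next lemma transfers this to Sobolev maps. It needs approximation only in $W^{1,2}$, not in the Skyrme energy.

**Lemma 5.** *For each $q\ge1$ there are $\varepsilon_q\in(0,1)$ and $C_q$ with the following property. Let $g\in W^{1,2}(S;\mathbb R^L)$ take values in a closed set $K$. Let $k\ge0$, $\delta>0$, $m>0$ and $0<\varepsilon\le\varepsilon_q$, and suppose that*
$$\int_S|\nabla g|^2+|\wedge^2\nabla g|^2\le m,\qquad \|(|g|-k)_+\|_{W^{1,2}(S)}\le\varepsilon\delta. \tag{3}$$
*Put $b=\varepsilon^qm^{1/4}$. Then there is $H\in W^{1,2}(S\times(0,1);\mathbb R^L)$, with traces $H_0=g$ and $H_1\in W^{1,2}(S)$, such that almost everywhere and for all $X$,*
$$\operatorname{dist}(H,K)\le C_qb,\qquad |H_1|\le k+\delta+C_qb, \tag{4}$$
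$$|\partial_XH|+|\partial_XH_1|\le C_q|\partial_Xg|,\qquad|\partial_tH\wedge\partial_XH|\le C_qb\,|\partial_Xg|. \tag{5}$$
*Moreover,*
$$\int_{S\times(0,1)}|\partial_tH|^2\le C_qb^4. \tag{6}$$

*Proof.* Let $g_j$ be the mollification of $g$ at scale $1/j$. Then $g_j\to g$ in $W^{1,2}$. As observed in [SU], Poincaré's inequality bounds $\operatorname{dist}(g_j(x),K)^2$ by a constant times the Dirichlet energy of $g$ on a disc of radius $1/j$. So $\operatorname{dist}(g_j,K)\to0$ uniformly.

The functions $f_j=(|g_j|-k)_+$ are smooth where positive and converge in $W^{1,2}$ to $(|g|-k)_+$. We take $j$ large, so that $\|f_j\|_{W^{1,2}}\le2\varepsilon\delta$.

**A large connected good set.** The embedding $W^{1,2}(S)\subset L^{4q}$ gives $|\{f_j>\delta/2\}|\le C\varepsilon^{4q}$. By the coarea formula and Sard's theorem, there is a regular value $a\in(\delta/2,\delta)$ with
$$\mathcal H^1(\{f_j=a\})\le C\delta^{-1}\|\nabla f_j\|_{L^2}\,|\{f_j>\delta/2\}|^{1/2}\le C\varepsilon^{2q}.$$
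This level set is a finite, possibly empty, union of disjoint smooth circles. If $\varepsilon_q$ is small, each circle bounds a disc of area at most $C$ times its squared length. Any two of the closed discs are nested or disjoint.

Let $Z_j$ be the complement of the union of the open discs. It is the closure of a connected open set, and $|S\setminus Z_j|\le C\varepsilon^{4q}$. In its interior $f_j\ne a$. Since $|\{f_j>a\}|<|Z_j|$, we get $f_j\le a$ on $Z_j$. Thus $|g_j|\le k+\delta$ on $Z_j$.

**Applying Lemma 4.** Define a metric by $|X|_{\gamma_j}^2=|\partial_Xg_j|^2+j^{-2}|X|^2$. Its area density is
$$\big(|\wedge^2\nabla g_j|^2+j^{-2}|\nabla g_j|^2+j^{-4}\big)^{1/2},$$
which converges in $L^1$ to $|\wedge^2\nabla g|$. By the Cauchy–Schwarz inequality, for large $j$,
$$\operatorname{Area}_{\gamma_j}(S\setminus Z_j)\le(m|S\setminus Z_j|)^{1/2}+o(1)\le Cb^2 .$$
Lemma 4, with a multiple of $b$ in place of $b$, gives homotopies $H^j$ starting at $g_j$.

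The distance function $\rho_j$ vanishes on $Z_j$, which covers at least half of $S$. It satisfies $|\nabla\rho_j|^2\le|\nabla g_j|^2+j^{-2}$. By the Sobolev–Poincaré inequality, for large $j$,
$$\int_S\rho_j^2\le C\Big(\int_{S\setminus Z_j}|\nabla\rho_j|\Big)^2\le C\varepsilon^{4q}m=Cb^4 .$$

**The limit.** Along a subsequence, $H^j\rightharpoonup H$ in $W^{1,2}(S\times(0,1))$ and $H^j_1\rightharpoonup H_1$ in $W^{1,2}(S)$. This gives $H_0=g$, (4) and (6).

Fix a smooth vector field $X$ on $S$. Then $|X|_{\gamma_j}\to|\partial_Xg|$ in $L^2$. Also $\partial_tH^j\wedge\partial_XH^j\to\partial_tH\wedge\partial_XH$ as distributions, by the weak continuity of $2\times2$ minors in $W^{1,2}$. So the pointwise bounds of Lemma 4 pass to the limit and give (5) for this $X$. A countable family of fields that is dense in every tangent plane completes the proof. ∎

As in [Lu], we will place homotopies in thin shells.

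**Lemma 6.** *Let $g$ satisfy the first inequality in (3). Let $H\in W^{1,2}(S\times(0,1);\mathbb R^L)$ satisfy*
$$|\partial_XH|\le C_0|\partial_Xg|,\qquad |\partial_tH\wedge\partial_XH|\le C_0\beta|\partial_Xg| .$$
*For $\frac12\le s\le1$ and $0<h\le\frac18$, put $W(y)=H\big(y/|y|,(s-|y|)/h\big)$. Then*
$$\int_{B_s\setminus B_{s-h}}F(\nabla W)\le C(C_0,\kappa)\Big(hm+\frac{\beta^2m}{h}+\frac1h\int|\partial_tH|^2\Big).$$

*Proof.* At each point choose an orthonormal basis $X_1,X_2$ with $\partial_{X_1}g\perp\partial_{X_2}g$. Then $|\partial_{X_1}g||\partial_{X_2}g|=|\wedge^2\nabla g|$. Consequently
$$|\partial_{X_1}H\wedge\partial_{X_2}H|\le C_0^2|\wedge^2\nabla g|,\qquad|\partial_tH\wedge\partial_{X_1}H\wedge\partial_{X_2}H|\le C_0^2\beta|\wedge^2\nabla g| .$$
The mixed $2\times2$ minors are bounded by hypothesis. Each minor of $\nabla W$ contains the radial derivative, and hence the factor $1/h$, at most once. Integrating in polar coordinates gives the claim. ∎

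## 3. Rescaling and almost minimality

### Minors

For $\xi\in\mathbb R^{L\times3}$ put $\mathcal M(\xi)=(\xi,\wedge^2\xi,\sqrt\kappa\wedge^3\xi)$, so that $F=|\mathcal M|^2$. Expanding minors gives
$$\mathcal M(A+\xi)=\mathcal M(A)+T_A\mathcal M(\xi). \tag{7}$$
Here $T_A$ is a block triangular linear map with identity diagonal blocks. It is polynomial in $A$, and $T_0=I$. Hence, for $|A|\le\Lambda$,
$$C_\Lambda^{-1}F(\xi)\le|T_A\mathcal M(\xi)|^2\le C_\Lambda F(\xi),\qquad F(A+\xi)\le C_\Lambda\big(|A|^2+F(\xi)\big). \tag{8}$$

Let $v\in W^{1,2}(B;\mathbb R^L)$ have $F(\nabla v)\in L^1$. Then $dv^j\wedge dv^k=d(v^jdv^k)$ as distributions. This closed form lies in $L^2$, so also $dv^i\wedge dv^j\wedge dv^k=d(v^i\,dv^j\wedge dv^k)$.

If $\tilde v$ is another such map and $\tilde v=v$ near $\partial B$, it follows that $\int_B\mathcal M(\nabla v)=\int_B\mathcal M(\nabla\tilde v)$. By (7), for every constant matrix $A$,
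$$\int_BF(\nabla v)-F(\nabla\tilde v)=\int_B|T_A\mathcal M(\nabla v-A)|^2-|T_A\mathcal M(\nabla\tilde v-A)|^2. \tag{9}$$

### Rescaling

Work in a coordinate ball $\Omega$ on which $u$ minimizes and $G$ is uniformly elliptic and Lipschitz. From now on, constants may depend on $N,V,\kappa$ and these bounds for $G$. They do not depend on $u$ or on the size of $\Omega$.

Put $L_x=G(x)^{-1/2}$ and $D_r(x)=x+rL_xB$. We always assume that $r\le1$ and $\overline{D_r(x)}\subset\Omega$. The map
$$u_{x,r}(y)=r^{-1}u(x+rL_xy),\qquad y\in B,$$
takes values in $N_r=r^{-1}N$. Among $N_r$-valued maps that agree with it near $\partial B$, it minimizes
$$\mathcal E(v;B)=\int_B\big(F_{G'}(\nabla v)+V(rv)\big)\,d\mathrm{vol}_{G'},\qquad G'(y)=L_xG(x+rL_xy)L_x .$$
Here $F_{G'}$ is $F$ computed in the metric $G'$, and a plain $F$ refers to the Euclidean metric. We have $G'(0)=I$ and $|\nabla G'|\le Cr$.

The nearest point projection $\pi_r$ onto $N_r$ is smooth within distance $c/r$ of $N_r$. Its derivative has operator norm
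$$\|D\pi_r(z)\|\le1+Cr\operatorname{dist}(z,N_r). \tag{10}$$

Write $(f)_U$ for the mean of $f$ on $U$, and define
$$A(x,r)=(\nabla u_{x,r})_B,\qquad w_{x,r}(y)=u_{x,r}(y)-(u_{x,r})_B-A(x,r)y,$$
$$\Phi(x,r)=\int_BF(\nabla w_{x,r}),\qquad\Psi(x,r)=\int_B|w_{x,r}|^2 .$$
Poincaré's inequality gives $\Psi\le C\Phi$.

**Lemma 7.** *Let $A=A(x,r)$ and $w=w_{x,r}$, and let $K$ be the essential range of $w$. Suppose that $|A|\le\Lambda$, $\Phi(x,r)\le1$ and $r\le r_0(\Lambda)$. If $\tilde w\in W^{1,2}(B;\mathbb R^L)$ equals $w$ near $\partial B$ and $\operatorname{dist}(\tilde w,K)\le1$, then*
$$\int_B|T_A\mathcal M(\nabla w)|^2\le\int_B|T_A\mathcal M(\nabla\tilde w)|^2+C_\Lambda r .$$

*Proof.* We may assume that the right side is finite. Put $v=u_{x,r}$ and $\tilde v=v-w+\tilde w$. By (9), it suffices to show that $\int F(\nabla v)\le\int F(\nabla\tilde v)+Cr$. So we may also assume that $\int F(\nabla\tilde v)\le\int F(\nabla v)$. The latter integral is at most $C$ by (8).

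The affine map $v-w$ has oscillation at most $2\Lambda$, so $\operatorname{dist}(\tilde v,N_r)\le1+2\Lambda$. Thus $\hat v=\pi_r\circ\tilde v$ is an admissible competitor for small $r$. By (10), $F(\nabla\hat v)\le(1+Cr)F(\nabla\tilde v)$. By Poincaré's inequality,
$$\int_B|V(r\hat v)-V(rv)|\le Cr\|\nabla\hat v-\nabla v\|_{L^2}\le Cr .$$
The claim now follows from $\mathcal E(v;B)\le\mathcal E(\hat v;B)$ and $G'=I+O(r)$. ∎

## 4. The hybrid inequality and the blow-up

**Proposition 8 (hybrid inequality).** *For every $\Lambda$ there are $C$ and $\lambda_0>0$ with the following property. Suppose that $|A(x,r)|\le\Lambda$, $r\le r_0(\Lambda)$, and $\Phi(x,r)\le\lambda^2$ with $0<\lambda\le\lambda_0$. Then for all $0<h\le\frac18$,*
$$\Phi(x,r/2)\le C\Big(h\lambda^2+\frac{\lambda^3+\Psi(x,r)}{h}+r\Big).$$

*Proof.* Let $w$ and $K$ be as in Lemma 7, and write $\Psi=\Psi(x,r)$. By Fubini's theorem, there is $s\in(\frac12,\frac34)$ such that the trace $g=w(s\,\cdot)$ lies in $W^{1,2}(S;K)$ and
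$$\int_S|\nabla g|^2+|\wedge^2\nabla g|^2\le m:=C\lambda^2,\qquad\int_S|g|^2\le C\Psi\le C\lambda^2 .$$
Apply Lemma 5 with $q=1$, $k=0$, $\delta=\lambda^{1/2}$ and $\varepsilon=C\lambda^{1/2}$. Then $b\le C\lambda$, and (4) and (6) give
$$|H_1|\le C\lambda^{1/2},\qquad\int_S|H_1|^2\le C(\Psi+\lambda^4).$$

Follow $H$ by the homotopy $(1-t)H_1$. The result $\tilde H$ joins $g$ to $0$. It satisfies the hypotheses of Lemma 6 with $\beta=\lambda^{1/2}$, and $\int|\partial_t\tilde H|^2\le C(\Psi+\lambda^4)$. Since $\operatorname{dist}(0,K)\le C\lambda$, all its values lie within $C\lambda^{1/2}\le1$ of $K$.

Let $\tilde w$ equal $w$ outside $B_s$, the shell map of $\tilde H$ on $B_s\setminus B_{s-h}$, and $0$ on $B_{s-h}$. Apply Lemma 7 and cancel the integrals over $B\setminus B_s$. By (8) and Lemma 6,
$$\int_{B_{1/2}}F(\nabla w)\le C\Big(h\lambda^2+\frac{\lambda^3+\Psi}{h}+r\Big).$$
Finally, $\nabla w_{x,r/2}(y)=\nabla w(y/2)-(\nabla w)_{B_{1/2}}$. So (8) gives $\Phi(x,r/2)\le C\int_{B_{1/2}}F(\nabla w)$. ∎

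Put $Y(x,r)=\Phi(x,r)+r^{1/2}$.

**Proposition 9 (decay).** *For every $\Lambda$ there are $\theta\in(0,\frac12)$ and $\varepsilon>0$ such that $|A(x,r)|\le\Lambda$ and $Y(x,r)\le\varepsilon$ imply $Y(x,\theta r)\le\frac12Y(x,r)$.*

*Proof.* Consider any sequence of minimizers, points $x_j$ and radii $r_j$, with uniform bounds on the metrics, such that
$$|A_j|\le\Lambda,\qquad\lambda_j^2:=Y(x_j,r_j)\to0,$$
where $A_j=A(x_j,r_j)$. Note that $r_j\le\lambda_j^4$. Put $z_j=w_{x_j,r_j}/\lambda_j$. Along a subsequence, $A_j\to A$, and $z_j\to z$ weakly in $W^{1,2}(B)$ and strongly in $L^2$. Also $\|\nabla z\|_{L^2}\le1$.

**The limit equation.** Write $\iota\xi=(\xi,0,0)$. The fields
$$\mu_j=\lambda_j^{-1}\mathcal M(\lambda_j\nabla z_j)=\big(\nabla z_j,\ \lambda_j\wedge^2\nabla z_j,\ \sqrt\kappa\,\lambda_j^2\wedge^3\nabla z_j\big)$$
are bounded in $L^2$. Their last two components tend to zero in measure, because $\nabla z_j$ is bounded in $L^2$. Hence $\mu_j\rightharpoonup\iota\nabla z$ in $L^2$.

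Let $\varphi\in C_c^\infty(B;\mathbb R^L)$. By (7),
$$\nu_j:=\lambda_j^{-1}\mathcal M(\lambda_j\nabla z_j+\lambda_j\nabla\varphi)-\mu_j=\lambda_j^{-1}\mathcal M(\lambda_j\nabla\varphi)+(T_{\lambda_j\nabla\varphi}-I)\mu_j .$$
So $\nu_j\to\iota\nabla\varphi$ strongly in $L^2$. For large $j$, Lemma 7 applies to $\tilde w=\lambda_j(z_j+\varphi)$ and gives
$$0\le\int_B\big(2\,T_{A_j}\mu_j\cdot T_{A_j}\nu_j+|T_{A_j}\nu_j|^2\big)+Cr_j\lambda_j^{-2}.$$
Let $j\to\infty$. Then replace $\varphi$ by $t\varphi$ and let $t\to0$ from both sides. We obtain
$$\int_BT_A\iota\nabla z\cdot T_A\iota\nabla\varphi=0 .$$
This system has constant coefficients, and $|\xi|^2\le|T_A\iota\xi|^2\le C|\xi|^2$. Interior estimates give $\sup_{B_{1/2}}|\nabla^2z|\le C$. Therefore, for $\rho=2^{-i}$ with $i\ge0$,
$$\lim_j\frac{\Psi(x_j,\rho r_j)}{\lambda_j^2}=\rho^{-5}\int_{B_\rho}\big|z-(z)_{B_\rho}-(\nabla z)_{B_\rho}y\big|^2\,dy\le C\rho^2. \tag{11}$$
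For $i=0$ this is just Poincaré's inequality.

**Using the hybrid inequality.** Put $a_i=\limsup_j\lambda_j^{-2}\Phi(x_j,2^{-i}r_j)$. Each $a_i$ is finite by (8), and $a_0\le1$. For fixed $i$ and large $j$ we have $|A(x_j,2^{-i}r_j)|\le\Lambda+1$.

Apply Proposition 8 at radius $2^{-i}r_j$, with $\lambda^2=\Phi(x_j,2^{-i}r_j)+r_j$. Together with (11), it gives
$$a_{i+1}\le Cha_i+Ch^{-1}4^{-i},$$
with $C$ independent of $i$. Fix $h$ with $Ch\le\frac18$. By induction $a_i\le C_*4^{-i}$, where $C_*$ does not depend on the sequence.

Choose $\theta=2^{-i}$ with $C_*\theta^2+\theta^{1/2}<\frac12$. Every sequence as above then has a subsequence with $\limsup_j\lambda_j^{-2}Y(x_j,\theta r_j)<\frac12$. If no $\varepsilon$ worked for this $\theta$, a sequence of counterexamples would contradict this. ∎

**Proposition 10 (regularity criterion).** *For every $\Lambda$ there is $\varepsilon_\Lambda>0$ such that $|A(x,r)|<\Lambda$ and $Y(x,r)<\varepsilon_\Lambda$ imply that $u$ is smooth near $x$. It is real analytic there if $G$, $N$ and $V$ are.*

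*Proof.* Use Proposition 9 with $\Lambda+1$. We have
$$|A(x,\theta r)-A(x,r)|\le C\theta^{-3/2}\Phi(x,r)^{1/2}.$$
If $\varepsilon_\Lambda$ is small, induction and summation of a geometric series give
$$|A(x,\theta^ir)|\le\Lambda+1,\qquad Y(x,\theta^ir)\le2^{-i}\varepsilon_\Lambda\qquad\text{for all } i .$$

The map $x\mapsto\mathcal M(\nabla u_{x,r})$ is continuous into $L^2(B)$. So the hypotheses, and hence this decay, hold at all nearby points. The ellipsoids $D_\rho(x)$ are uniformly comparable to balls. Campanato's criterion now shows that $\nabla u$ is Hölder continuous near $x$.

In a chart of $N$, the map $u$ is therefore a $C^{1,\alpha}$ extremal of an integral $\int f(x,u,\nabla u)$ with smooth $f$. Minors are affine along rank-one lines, so the quartic and sextic terms are convex along such lines. The Dirichlet term then gives the strict Legendre–Hadamard condition. Under this condition, $C^{1,\alpha}$ extremals are smooth, and analytic if $f$ is analytic [Mo, Chapter 6]. ∎

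**Proof of Theorem 1(a).** Almost every $x$ is an $L^2$ Lebesgue point of $\mathcal M(\nabla u)$. At such a point, (7) and (8) give $A(x,r)\to\nabla u(x)L_x$ and $\Phi(x,r)\to0$ as $r\to0$. Proposition 10 applies. It also applies at every point where $u$ is smooth, which gives the analyticity statement. ∎

## 5. Continuity outside a set of dimension one

The next estimate needs no smallness assumption. Its proof is a De Giorgi iteration in which Lemma 5 replaces the cut-off function.

**Proposition 11.** *Let $0<\eta<1$, $v=u_{x,r}$ and $m=1+\int_BF(\nabla v)$. Then*
$$\operatorname*{ess\,osc}_{B_{1/2}}v\le C_\eta\, m^{(1+\eta)/2}.$$

*Proof.* Put $\ell=\Theta m^{(1+\eta)/2}$, where $\Theta\ge1$ will be chosen depending on $\eta$. Let $c_0>0$ be a small constant depending on $N$. If $r\ell\ge c_0$, then $\operatorname{osc}v\le\operatorname{diam}(N)/r\le C\ell$ and we are done. So assume $r\ell<c_0$.

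Let $p\in N_r$ be a point nearest to $(v)_B$. Then $\int_B|v-p|^2\le Cm$. Put $f_k=(|v-p|-k)_+$.

**Step 1: folding the target.** For $0<k\le\ell$ and $z\in N_r$, put $\rho=|z-p|$ and
$$P_k(z)=\pi_r\big(p+\tau(z-p)\big),\qquad
\tau=\begin{cases}1,&\rho\le k,\\ (3k-\rho)/(2\rho),&k\le\rho\le3k,\\0,&\rho\ge3k.\end{cases}$$
For $k<\rho<3k$, the argument of $\pi_r$ lies within $3k(1-\tau)$ of $z$. If $c_0$ is small, (10) gives $\|D\pi_r\|\le1+\frac12(1-\tau)$ there.

In this region, the inner map multiplies lengths by $\frac12$ in the radial direction and by $\tau$ in the orthogonal directions. Since $\tau(3-\tau)/2\le1$, every vector $\zeta$ tangent to $N_r$ satisfies
$$|DP_k\,\zeta|^2\le|\zeta|^2-\tfrac7{16}|d\rho(\zeta)|^2 .$$
On $\{\rho\le k\}$ the map $P_k$ is the identity, and on $\{\rho\ge3k\}$ it is constant. So composing a Sobolev map with $P_k$ multiplies its derivative almost everywhere by a linear map of norm at most one. Moreover,
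$$F_{G'}(\nabla(P_k\circ v))\le F_{G'}(\nabla v)-c|\nabla f_k|^2. \tag{12}$$

**Step 2: the iteration.** For $i\ge0$ put
$$k_i=(1-2^{-i})\ell,\qquad s_i=\tfrac12+2^{-i-1},\qquad y_i=\ell^{-2}\|f_{k_i}\|^2_{W^{1,2}(B_{s_i})}.$$
We claim that there is $C_1\ge2$, depending on $\eta$ but not on $\Theta$, such that
$$y_i\le C_1^{-(i+1)}m^{-\eta}\quad\Longrightarrow\quad y_{i+1}\le C_1^{i+1}y_i^3. \tag{13}$$
Since $y_0\le C\Theta^{-2}m^{-\eta}$, the hypothesis of (13) holds for $i=0$ if $\Theta$ is large. It then holds for all $i$ by induction. So $y_i\to0$, and $|v-p|\le\ell$ almost everywhere on $B_{1/2}$. It remains to prove (13), and we may assume $y_i>0$.

**Step 3: the competitor.** Choose $s\in(s_{i+1},s_i)$ such that $g=v(s\,\cdot)-p$ lies in $W^{1,2}(S;N_r-p)$ and
$$\int_S|\nabla g|^2+|\wedge^2\nabla g|^2\le m_i:=C2^im,\qquad\|(|g|-k_i)_+\|^2_{W^{1,2}(S)}\le C2^i\ell^2y_i .$$
Then (3) holds with $m_i$ in place of $m$, and with
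$$k=k_i,\qquad\delta=2^{-i-2}\ell,\qquad\varepsilon=C(8^iy_i)^{1/2}.$$
Note that $k_{i+1}=k_i+2\delta$. Take $q=6+3/\eta$ and $h=\varepsilon^q$, so that $b=hm_i^{1/4}$. Since $y_i\le m^{-\eta}$,
$$hm_i^{3/2}\le C_2^{i+1}y_i^3, \tag{14}$$
where $C_2$ does not depend on $C_1$. For large $C_1$, the hypothesis of (13) therefore ensures
$$\varepsilon\le\varepsilon_q,\qquad h\le\tfrac18,\qquad 2C_qb\le2^{-i-2}\le\min(1,\delta).$$

Let $H$ be given by Lemma 5, and put $\hat H=\pi_r(p+H)$ and $P=P_{k_{i+1}}$. The projection is defined by (4), because $r\le r\ell<c_0$. Also by (4),
$$|\hat H_1-p|\le k_i+\delta+2C_qb\le k_{i+1}.$$
Hence $P\circ\hat H_1=\hat H_1$.

We may therefore follow $\hat H$ by the time reversal of $P\circ\hat H$. This gives an $N_r$-valued homotopy from $v(s\,\cdot)$ to $P\circ v(s\,\cdot)$. It satisfies (6) and the hypotheses of Lemma 6 with $\beta=b$, up to constants.

Define a competitor as follows. Outside $B_s$ it equals $v$. On $B_s\setminus B_{s-h}$ it is the shell map of this homotopy. On $B_{s-h}$ it equals $P\circ v\big(sy/(s-h)\big)$.

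By Lemma 6, the energy in the shell, including the bounded potential, is at most
$$C\big(hm_i+h^{-1}b^2m_i+h^{-1}b^4\big)\le Chm_i^{3/2}.$$
Since $G'$ is Lipschitz, the energy in $B_{s-h}$ is at most
$$(1+Ch)\,\mathcal E(P\circ v;B_s)\le\mathcal E(P\circ v;B_s)+Chm .$$

**Step 4: proof of (13).** Let $U_i=B_{s_i}\cap\{f_{k_{i+1}}>0\}$. In $B_s$, the maps $v$ and $P\circ v$ differ only on $U_i$. Minimality and (12) give
$$\int_{B_s}|\nabla f_{k_{i+1}}|^2\le Chm_i^{3/2}+C|U_i| ,$$
where the last term accounts for $V$. On $U_i$ we have $f_{k_i}\ge2\delta$. So the embedding $W^{1,2}\subset L^6$ yields
$$|U_i|\le C\,64^iy_i^3,\qquad\int_{B_{s_i}}f_{k_{i+1}}^2\le\|f_{k_i}\|_{L^6(B_{s_i})}^2|U_i|^{2/3}\le C\,16^i\ell^2y_i^3 .$$
With (14) and $\ell\ge1$, this gives $y_{i+1}\le C_3^{i+1}y_i^3$, where $C_3$ does not depend on $C_1$. Taking $C_1\ge C_3$ proves (13). ∎

**Proof of Theorem 1(b).** At Lebesgue points let $u(x)$ be the Lebesgue value. Elsewhere choose $u(x)$ in the intersection of the essential ranges of $u$ on the balls $B_r(x)$, which is nonempty by compactness. For this representative, oscillation and essential oscillation agree on open sets.

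For $0<\beta<1$ let
$$\Sigma_\beta=\Big\{x:\ \limsup_{r\to0}r^{-1-2\beta}E(u;B_r(x))>0\Big\}.$$
The energy density is locally integrable, so $\mathcal H^{1+2\beta}(\Sigma_\beta)=0$ [EG, §2.4.3].

If $x\notin\Sigma_\beta$, then $m\le Cr^{2\beta-2}$ in Proposition 11 for small $r$. Hence
$$\operatorname{osc}_{D_{r/2}(x)}u\le C_\eta\, r^{1-(1-\beta)(1+\eta)} .$$
Since $\eta$ is arbitrary, the oscillation is $O(r^\alpha)$ for every $\alpha<\beta$.

Thus the points of discontinuity lie in $\bigcap_{\beta>0}\Sigma_\beta$, which has dimension at most $1$. The points where the bound $O(r^\alpha)$ fails lie in $\bigcap_{\beta>\alpha}\Sigma_\beta$, which has dimension at most $1+2\alpha$. ∎

## 6. Minimizers with prescribed charge

Let $\omega$ be the volume form of $N$, normalized to total volume one. For $N=S^3$ the charge is $Q(u)=\int u^*\omega$. For $N=S^2$ and $u$ of finite energy, the form $u^*\omega$ is closed. The charge is then $Q(u)=\int a_u\wedge u^*\omega$, where $a_u$ is its coclosed primitive in $L^3$.

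We use the known fact that **$Q$ is an integer on finite-energy maps** from $\mathbb R^3$ or $S^3$. For the degree see [EMü] and, on $S^3$, [GLZ, §3]. For the Hopf invariant see [AK2] and [GLZ, §3]. On $S^3$, neither $Q$ nor the class of finite-energy maps depends on the metric.

**Proof of Theorem 2.** Suppose that $v=u$ outside a ball $U$ and that $E(v;U)<E(u;U)=:e$.

If $N=S^3$, then $|u^*\omega|\le C|du||\wedge^2du|\le CF(du)$, and likewise for $v$. So $|Q(u)-Q(v)|\le Ce$.

If $N=S^2$, then $|u^*\omega|^{3/2}\le CF(du)$, and likewise for $v$. The linear map from a closed 2-form to its coclosed primitive is bounded from $L^{3/2}$ to $L^3$. Therefore
$$|Q(u)-Q(v)|\le C\|u^*\omega-v^*\omega\|_{3/2}\big(\|u^*\omega\|_{3/2}+\|v^*\omega\|_{3/2}\big)\le Ce^{2/3}E(u;M)^{2/3}.$$

By absolute continuity of the integral, there is $r_1>0$ such that these bounds are less than $1$ for every ball $U$ of radius $r_1$. Integrality then gives $Q(v)=Q(u)$, which contradicts minimality. So $u$ minimizes on every ball of radius $r_1$.

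Now let $M=\mathbb R^3$. Fix $r<r_1$ with $r^{1/2}$ smaller than the threshold of Proposition 10 for $\Lambda=1$. Since the total energy is finite, $A(x,r)\to0$ and $\Phi(x,r)\to0$ as $|x|\to\infty$. By Proposition 10, $\Sigma$ is bounded. ∎

**Proof of Corollary 3.** Suppose that all minimizers of charge $n$ for $G_0$ are smooth. Suppose also that $G_j\to G_0$ in $C^1$, and that $u_j$ is a minimizer of charge $n$ for $G_j$ with a singular point $x_j$. Then $(u_j)$ is a minimizing sequence for $G_0$.

Along a subsequence, $x_j\to x_0$, and $u_j\to u$ weakly in $W^{1,2}$ and almost everywhere. Weak continuity of minors gives $\wedge^2du_j\rightharpoonup\wedge^2du$ in $L^2$, and hence $u_j^*\omega\rightharpoonup u^*\omega$ in $L^2$. The primitives converge strongly in $L^2$, so $Q(u)=n$.

By lower semicontinuity, $u$ is a minimizer for $G_0$, and hence smooth. The energies converge, so $\mathcal M(du_j)\to\mathcal M(du)$ strongly in $L^2$.

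In particular, the energy densities are equi-integrable. By the proof of Theorem 2, all $u_j$ minimize on one fixed coordinate ball about $x_0$. Since $u$ is smooth, the hypotheses of Proposition 10 hold for $u$ at $x_0$, for some $\Lambda$ and $r$. By strong convergence, they hold for $u_j$ at $x_j$ when $j$ is large. The constants are uniform in $j$, so $u_j$ is smooth near $x_j$, a contradiction. ∎
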